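\documentclass[12pt]{amsart}
\usepackage{amssymb,tikz-cd}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\point}{\medskip\par\noindent\refstepcounter{subsection}\thesubsection. }
\newcommand{\tpoint}[1]{\point{\bf #1. ---} }
\newcommand{\epoint}[1]{\point{\em #1.} }
\newcommand{\bpoint}[1]{\point{\bf #1.} }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\pagestyle{plain}
\title{Atiyah--Hirzebruch classes on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a smooth projective rationally connected complex variety with a $p$-torsion class of degree $4$ that fails to be algebraic for topological reasons. We also show that the mod $p$ cohomology of the classifying space of any connected linear algebraic group is detected, in any range of degrees, by a torsor on such a variety. Both results follow from an embedding theorem for projective varieties with a finite \'etale Galois cover.
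\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Atiyah and Hirzebruch \cite{AH} disproved the integral Hodge conjecture by carrying torsion classes from the classifying space of a finite group to a smooth projective variety. They used the construction of Godeaux and Serre \cite{Se1}, in which one divides a complete intersection by a free action. Many later examples follow the same route, for instance those of Totaro \cite{To}. These quotients have nontrivial fundamental group, so they are never rationally connected. We show that they can be embedded in rationally connected varieties in such a way that the relevant classes and torsors extend.

The idea is the following (see Figure~\ref{f:main}). A nontrivial finite group cannot act freely on a Fano manifold, because each element has a fixed point by the holomorphic Lefschetz formula. But this only forces \emph{cyclic} subgroups to have fixed points, and cyclic groups do no harm: they lie in tori, and the line bundles attached to their characters extend across a resolution of the quotient. So we embed a given free action in an action on a Fano manifold in which, one prime at a time, only cyclic groups appear near the non-free locus.

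\begin{figure}[ht]
\[
\begin{tikzcd}[column sep=large]
Y' \ar[r,hook] \ar[d,"\text{\'etale}"'] & Z \ar[d] & \\
Y \ar[r,hook] & Z/\Gamma & X \ar[l,"\text{resolution}"']
\end{tikzcd}
\]
\caption{The variety $Z$ is Fano, so $X$ is rationally connected. The resolution is an isomorphism near $Y$.}\label{f:main}
\end{figure}

\bpoint{The problem}
By blowing up projective space along a known counterexample, one obtains rational varieties with non-algebraic torsion classes in degree $6$ and higher. This cannot work in degree $4$, where the failure of the integral Hodge conjecture is a birational invariant (Soul\'e and Voisin \cite{SV}). Voisin \cite{Voi} asked whether the conjecture holds in degree $4$ for rationally connected varieties. (For the companion question on curve classes, a positive answer is given in the recent preprint \cite{RC}.) Colliot-Th\'el\`ene and Voisin \cite{CTV} showed that it does not, using the examples of \cite{CTO}, and Schreieder \cite{Sch} gave counterexamples in every dimension at least $4$. These proofs work with the unramified cohomology of the function field. They do not show that the non-algebraic class is torsion, or that the obstruction is topological. Diaz \cite{Di} found non-algebraic torsion classes of degree $4$ on varieties whose Chow groups have finite rank.

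As far as we know, the following two questions have remained open.
\begin{itemize}
\item Can a rationally connected variety have a non-algebraic \emph{torsion} class of degree $4$? Can the obstruction of Atiyah and Hirzebruch be nonzero on it?
\item Which classifying spaces are detected by smooth projective rationally connected varieties?
\end{itemize}
The closest earlier result on the second question is due to Ottem and Rennemo \cite{OR}, whose Fano manifolds approximate the classifying space of one particular group, the identity component of $GO(4)$. At the level of function fields, Bogomolov and Tschinkel \cite{BT} showed that unramified classes over $\overline{\F}_p$ are induced from quotients of products of projective spaces by finite abelian groups. Here we need classes on the smooth projective variety itself, so that Steenrod operations can be applied to them.

\bpoint{Main results}
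Everything rests on the following statement.

\tpoint{Theorem (embedding theorem)}\label{t:embed}
{\em Let $Y$ be a projective variety, and let $Y'\to Y$ be an \'etale Galois cover with finite group $\Gamma$. There is a closed embedding of $Y$ in a smooth projective rationally connected variety $X$ with the following properties.
\begin{enumerate}
\item[(a)] The image in $H^*(Y,\Z)$ of any class in $H^*(\Gamma,\Z)$ extends to $X$.
\item[(b)] Let $\Lambda$ be an abelian group, and suppose $u\in H^*(\Gamma,\Lambda)$ restricts to zero on every cyclic subgroup. Then the image of $u$ in $H^*(Y,\Lambda)$ extends to $X$.
\item[(c)] Suppose $\Gamma$ is a $p$-group. For every homomorphism from $\Gamma$ to a connected linear algebraic group $G$, the induced $G$-torsor on $Y$ extends to a $G$-torsor on $X$.
\end{enumerate}}

The proof is completed in \S\ref{s:proof}. In \S\ref{s:cons} we apply it to Godeaux--Serre varieties and answer the two questions.

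\tpoint{Theorem (non-algebraic torsion)}\label{t:AH}
{\em For every prime $p$ there are a smooth projective rationally connected variety $X$ and a class $\alpha\in H^4(X,\Z)$ of order $p$ whose reduction modulo $p$ is not killed by the Milnor operation $Q_1$. Hence $\alpha$ is not algebraic, either on $X$ or on any smooth projective variety homotopy equivalent to $X$.}

\tpoint{Theorem (classifying spaces)}\label{t:BG}
{\em Let $G$ be a connected linear algebraic group, $p$ a prime, and $n$ a positive integer. There is a $G$-torsor on a smooth projective rationally connected variety $X$ such that $H^i(BG,\F_p)\to H^i(X,\F_p)$ is injective for all $i\le n$.}

\medskip
Some connectedness hypothesis is needed: $X$ is simply connected, so the statement fails for $G=\Z/p$. We also obtain rationally connected varieties whose homotopy type forces nonzero unramified cohomology in any prescribed degree $i\ge2$ (Corollary~\ref{c:nr}).

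\epoint{What is not proved}
Our varieties are resolutions of quotients of Fano manifolds, and their dimension is large. We do not know whether they can be chosen to be Fano or unirational. We prove Theorem~\ref{t:embed}(c) only for $p$-groups, which is why Theorem~\ref{t:BG} treats one prime at a time.

\bpoint{Standing assumptions}
We work over $\C$. Cohomology is singular cohomology, and groups act trivially on coefficients. A Galois cover with group $\Gamma$ is a $\Gamma$-torsor, and need not be connected. Torsors are locally trivial in the \'etale topology. A Fano manifold is a smooth projective variety with ample anticanonical bundle.

\section{Cyclically ramified actions, and extension across the branch locus}\label{s:cyclic}

\epoint{Definition}
Let a finite group $\Gamma$ act on a smooth projective variety $Z$, and let $Z^\circ$ be the open set of points with trivial stabilizer. We call the action \emph{cyclically ramified} if $Z^\circ$ is nonempty and, for each connected component $F$ of $Z\setminus Z^\circ$, the group
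\[
\Gamma_F=\{g\in\Gamma : gF=F\}
\]
is cyclic. This asks for more than cyclic stabilizers of points.

For $p$-groups the condition can be tested on two kinds of subgroups. A \emph{test pair} $(D,C)$ consists of a group $D$ isomorphic to $(\Z/p)^2$ or, if $p=2$, to the quaternion group $Q_8$, and a central subgroup $C\subset D$ of order $p$.

\tpoint{Lemma}\label{l:test}
{\em Let a finite $p$-group $\Gamma$ act on a smooth projective variety $Z$, with $Z^\circ\ne\emptyset$. Suppose that for every test pair $(D,C)$ with $D\subset\Gamma$, no connected component of the fixed locus $Z^C$ is stable under $D$. Then the action is cyclically ramified.}

\begin{proof}
A $p$-group with exactly one subgroup of order $p$ is cyclic or generalized quaternion \cite[Thm.~IV.4.3]{Br}. So if $P$ is a noncyclic $p$-group and $C\subset P$ is central of order $p$, then $C$ belongs to a test pair $(D,C)$ with $D\subset P$. Indeed, either $P$ has a second subgroup $C'$ of order $p$ and we take $D=C\times C'$, or $P$ is generalized quaternion and contains a copy of $Q_8$ with center $C$.

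If the stabilizer of a point $z$ were not cyclic, it would therefore contain a test pair, and $D$ would preserve the component of $Z^C$ through $z$. Hence every nontrivial stabilizer is cyclic and has exactly one subgroup of order $p$. It follows that $Z\setminus Z^\circ$ is the disjoint union of the closed sets $Z^C$, as $C$ runs over the subgroups of order $p$.

Now let $F$ be a component of $Z^C$. As $F$ determines $C$, the group $\Gamma_F$ normalizes $C$. A normal subgroup of order $p$ in a $p$-group is central. If $\Gamma_F$ were not cyclic, the first paragraph would give a test pair $(D,C)$ with $D$ preserving $F$.
\end{proof}

\tpoint{Proposition}\label{p:extend}
{\em Suppose the action of $\Gamma$ on $Z$ is cyclically ramified. Let $\sigma:X\to Z/\Gamma$ be a projective resolution which is an isomorphism over $X^\circ=Z^\circ/\Gamma$. Use the $\Gamma$-torsor $Z^\circ\to X^\circ$ to pull back classes from $B\Gamma$ to $X^\circ$.
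\begin{enumerate}
\item[(a)] Every class in $H^*(\Gamma,\Z)$ extends from $X^\circ$ to $X$.
\item[(b)] So does every class in $H^*(\Gamma,\Lambda)$ that vanishes on all cyclic subgroups.
\item[(c)] For every $\rho:\Gamma\to G$ with $G$ a connected linear algebraic group, there is an algebraic $G$-torsor on $X$ whose restriction to $X^\circ$ is holomorphically isomorphic to the torsor induced by $\rho$.
\end{enumerate}}

\begin{proof}
We use the classical topology. Choose a $\Gamma$-invariant Riemannian metric on $Z$. For each component $F$ of $Z\setminus Z^\circ$, let $U_F$ be its open $\varepsilon$-neighborhood, with $\varepsilon$ so small that these sets are disjoint. Then $U_F/\Gamma_F$ is an open subset of $Z/\Gamma$. Put $X_F=\sigma^{-1}(U_F/\Gamma_F)$. Taking one $F$ from each orbit, we get an open cover
\[
X=X^\circ\cup\coprod_F X_F,\qquad X^\circ\cap X_F=(U_F\setminus F)/\Gamma_F.
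\]
Over $X^\circ\cap X_F$, our $\Gamma$-torsor is induced from the $\Gamma_F$-torsor $U_F\setminus F$.

Each character of $\Gamma_F$ thus defines a line bundle on $X^\circ\cap X_F$. \emph{This line bundle extends holomorphically to $X_F$.} To see this, take the corresponding eigensheaf in the direct image of $\oh_{U_F}$ on $U_F/\Gamma_F$, pull it back to $X_F$, and pass to the double dual. The result is a reflexive sheaf of rank one on a complex manifold, hence a line bundle.

For (a), recall that the integral cohomology ring of the cyclic group $\Gamma_F$ is generated by the first Chern class of a faithful character. So the restriction of our class to $X^\circ\cap X_F$ extends to $X_F$, for every $F$. The Mayer--Vietoris sequence then gives an extension from $X^\circ$ to $X$. In (b) the restrictions to $X^\circ\cap X_F$ are zero, and we conclude in the same way.

For (c), the group $\rho(\Gamma_F)$ is generated by one semisimple element. Since $G$ is connected, it lies in a torus $T_F\subset G$ \cite[Thm.~11.10]{Bor}. So over $X^\circ\cap X_F$ the $G$-torsor is induced from a $T_F$-torsor, which is given by a list of line bundles of the kind just considered. It therefore extends to $X_F$. Gluing gives a holomorphic principal $G$-bundle on the projective variety $X$, and such a bundle is algebraic \cite[\S6]{Se2}.
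\end{proof}

\epoint{Remark: why projective space does not suffice}
If $\Gamma$ is abelian and $V$ is a representation, then $\PP(V)/\Gamma$ is rational, so its resolutions have no non-algebraic torsion in degree $4$. The trouble is that $\Gamma$ fixes a point of $\PP(V)$. That noncyclic stabilizers are what obstruct the extension of classes is the principle behind Bogomolov's computation of the Brauer group of linear quotients \cite{Bog}.

\section{Fano complete intersections through a given free action}\label{s:fano}

In this section we treat a single test pair.

\tpoint{Proposition}\label{p:fano}
{\em Let $(D,C)$ be a test pair, and let $D$ act freely on a reduced projective scheme $Y'$. Then $Y'$ has a $D$-equivariant closed embedding in a Fano manifold $Z$ such that $Z^C$ is finite and $Z^D$ is empty.}

\medskip
The variety $Z$ will be cut out by diagonal forms of degree $p$, as in Godeaux's examples. The count leaves no room to spare. If $C$ has $p$ eigenspaces of dimension $k+1$, then we need $k$ equations to make the fixed locus finite, and the resulting canonical bundle is $\oh(pk-p(k+1))=\oh(-p)$. One more equation would make it trivial. So we must choose exactly $k$ equations that vanish on $Y'$, span a representation of $D$, and define a smooth variety.

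\bpoint{Sections on $Y'$}\label{s:sections}
Put $A=D/C$ and $a=|A|$. The group $A$ is abelian and nontrivial. Write $\widehat A$ for its character group.

Let $L$ be the pullback to $Y'$ of a high power of an ample line bundle on $Y'/D$, so that $L$ is very ample and $D$ acts on its sections. For each character $t$ of $C$, let $E_t\subset H^0(Y',L)$ be the $t$-eigenspace. Put
\[
B=H^0(Y',L^{\otimes p})^C,\qquad b=\dim B.
\]
Then $B$ is a representation of $A$. We take the power so high that
\begin{equation}\label{eq:span}
\text{for each $t$, the elements $s^p$ with $s\in E_t$ span $B$.}
\end{equation}
This is possible for the following reason. We have $E_t=H^0(Y'/C,L\otimes N_t)$ for a line bundle $N_t$ with $N_t^{\otimes p}\cong\oh$. So the multiplication map $\Sym^pE_t\to B$ is surjective for all sufficiently high powers \cite[Ex.~1.2.22]{La}, and $\Sym^pE_t$ is spanned by $p$th powers.

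\bpoint{Coordinates and diagonal forms}\label{s:coords}
Fix an integer $m$ with
\[
m\ge(a+1)b\quad\text{and}\quad m\ge\dim H^0(Y',L),
\]
and put $k=am-1$. Define a representation $V$ of $D$ by
\[
V^\vee=\bigoplus_t\,(\Ind_C^D t)^{\oplus m}.
\]
We call its $pm$ summands \emph{blocks}. A block $O$ of type $t$ has a generator $x_O$ on which $C$ acts by $t$, and a basis $\{g\cdot x_O\}$, where $g$ runs over representatives of $D/C$. Together these bases give coordinates $(x_j)_{j\in I}$ on $V$. We identify each block with its set of $a$ indices, and we write $I_t$ for the union of the blocks of type $t$. Thus $|I_t|=k+1$.

Let $M\subset\Sym^pV^\vee$ be the span of the monomials $x_j^p$. The group $C$ acts trivially on $M$, and $A$ permutes the monomials of each block simply transitively. So $M=\bigoplus_OM_O$, with $M_O=\C[A]\cdot x_O^p$ a regular representation. For $S\subset I$, let
\[
\pi_S:M\to\C^S
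\]
record the coefficients of the monomials $x_j^p$ with $j\in S$.

Choose a section $s_O\in E_t$ for each block $O$ of each type $t$. By Frobenius reciprocity, $x_O\mapsto s_O$ defines a $D$-equivariant map $V^\vee\to H^0(Y',L)$. It induces an $A$-equivariant map
\[
\ev:M\to B,
\]
whose kernel we call $K$. For general $s_O$ the map $V^\vee\to H^0(Y',L)$ is surjective, and we get an equivariant closed embedding $Y'\subset\PP(V)$. Then $K$ is the space of diagonal forms vanishing on $Y'$.

Finally, fix a \emph{nontrivial} character $\chi_0\in\widehat A$. Put $w_{\chi_0}=m-1$ and $w_\chi=m$ for $\chi\ne\chi_0$, so that $\sum_\chi w_\chi=k$.

\tpoint{Lemma}\label{l:W}
{\em For general sections $s_O$, there is a subrepresentation $W\subset K$, containing each $\chi\in\widehat A$ with multiplicity $w_\chi$, such that $\pi_S:W\to\C^S$ is an isomorphism for every $S\subset I$ with $|S|=k$.}

\begin{proof}
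Fix $S$ with $|S|=k$. For $\Xi\subset\widehat A$, a subscript $\Xi$ denotes the sum of the $\chi$-eigenspaces with $\chi\in\Xi$. Put
\[
w(\Xi)=\sum_{\chi\in\Xi}w_\chi,\qquad r_O(\Xi)=\dim\pi_S(M_{O,\Xi}),\qquad r(\Xi)=\dim\pi_S(M_\Xi)=\sum_Or_O(\Xi).
\]

{\em (i) We have $r(\widehat A)=k$, and $r(\Xi)\ge|\Xi|\,m$ for $\Xi\ne\widehat A$. In particular $r(\Xi)\ge w(\Xi)$ for all $\Xi$.}

The first assertion is clear. For the second, the space $M_{O,\Xi}$ has dimension $|\Xi|$, so there is a subset $J\subset O$ of size $|\Xi|$ such that $\pi_J$ maps $M_{O,\Xi}$ isomorphically onto $\C^J$. Since $M_{O,\Xi}$ is $A$-stable, each translate $gJ$ has the same property. Hence $r_O(\Xi)\ge|gJ\cap S|$ for all $g\in A$. Averaging over $g$ gives $r_O(\Xi)\ge|\Xi|\,|S\cap O|/a$. Summing over the blocks, we find
\[
r(\Xi)\ge|\Xi|\,k/a=|\Xi|\,m-|\Xi|/a.
\]
As $r(\Xi)$ is an integer and $|\Xi|<a$, the assertion follows.

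{\em (ii) For general sections, $\dim\pi_S(K_\Xi)\ge w(\Xi)$.}

Let $M'=M_\Xi\cap\ker\pi_S$. It is the direct sum of the spaces $M'_O=M'\cap M_O$. Say that $\chi\in\Xi$ \emph{occurs} at $O$ if some element of $M'_O$ has a nonzero $\chi$-component. This notion does not depend on the sections. There are two cases.

Suppose first that every $\chi\in\Xi$ occurs at $ab$ or more blocks. Then we can assign to each $\chi\in\Xi$ a set of $b$ blocks at which it occurs, in such a way that these sets are disjoint. For $O$ assigned to $\chi$, choose $v_O=\lambda_O\cdot x_O^p\in M'_O$, with $\lambda_O\in\C[A]$ and $\chi(\lambda_O)\ne0$. As $s_O$ varies, the vectors $\ev(v_O)=\lambda_O\cdot s_O^p$ span $\lambda_OB$ by \eqref{eq:span}, and $\lambda_OB$ contains $B_\chi$. We now choose these sections one at a time. If the span of the vectors $\ev(v_O)$ obtained so far does not contain $B_\chi$, we use the next block assigned to $\chi$ to enlarge it. Since $\dim B=b$, the span contains $B_\chi$ after at most $b$ such steps. Thus $\ev(M')=B_\Xi$ for one choice of sections, and hence for a general choice. Any element of $M_\Xi$ can then be corrected by an element of $M'$ so as to lie in $K_\Xi$. So $\pi_S(K_\Xi)=\pi_S(M_\Xi)$, and (i) gives the inequality.

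Suppose instead that some $\chi\in\Xi$ occurs at fewer than $ab$ blocks, and put $\Xi'=\Xi\setminus\{\chi\}$. At a block where $\chi$ does not occur, $\pi_S$ has the same kernel on $M_{O,\Xi}$ as on $M_{O,\Xi'}$, so $r_O(\Xi)=r_O(\Xi')+1$. At the other blocks $r_O(\Xi)\ge r_O(\Xi')$. There are $pm\ge2m$ blocks, so (i) gives
\[
r(\Xi)\ge r(\Xi')+2m-ab\ge|\Xi|\,m+m-ab.
\]
The codimension of $K_\Xi$ in $M_\Xi$ is at most $b$, and $m\ge(a+1)b$. Therefore $\dim\pi_S(K_\Xi)\ge|\Xi|\,m\ge w(\Xi)$.

{\em (iii) Conclusion.}

There are finitely many pairs $(S,\Xi)$, so general sections satisfy (ii) for all of them. Rado's theorem \cite{Ra} says that from subspaces $P_1,\dots,P_k$ of a finite-dimensional vector space one can select linearly independent vectors $e_i\in P_i$, provided that any $j$ of the subspaces span a space of dimension at least $j$. By (ii), it applies to the list in which $\pi_S(K_\chi)$ appears $w_\chi$ times. So, for each $S$, the $k$-tuples in $\prod_\chi K_\chi^{w_\chi}$ that map to a basis of $\C^S$ form a nonempty open set. Choose a tuple in the intersection of these open sets, and let $W$ be its span.
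\end{proof}

\epoint{Proof of Proposition~\ref{p:fano}}
Choose general sections, and let $Z\subset\PP(V)$ be the zero scheme of the space $W$ of Lemma~\ref{l:W}. It is $D$-stable and contains $Y'$.

Let $[x]\in Z$. Then $x$ has more than $k$ nonzero coordinates. Otherwise its support would lie in a set $S$ of size $k$, and the surjectivity of $\pi_S:W\to\C^S$ would force $x=0$. Now choose $S$ of size $k$ inside the support of $x$. The corresponding $k\times k$ minor of the Jacobian matrix is the determinant of $\pi_S|_W$ multiplied by $\prod_{j\in S}px_j^{p-1}$, which is nonzero. So $Z$ is a smooth complete intersection. It has dimension $(p-1)(k+1)>0$, hence is connected, and $\omega_Z=\oh_Z(-p)$. Thus $Z$ is a Fano manifold.

Suppose $[x]\in Z$ is fixed by $C$. Then $x$ is supported in one of the sets $I_t$. Consider the $A$-equivariant map $\pi_{I_t}:W\to\C^{I_t}\cong\C[A]^{\oplus m}$. It is injective, so by our choice of multiplicities its cokernel is a line on which $A$ acts by $\chi_0$. Evaluation at $x$ is a nonzero linear functional on this cokernel. This determines $(x_j^p)_{j\in I_t}$ up to a scalar, so $Z^C$ is finite.

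If $[x]$ were fixed by $D$, then $D$ would act on $x$ by a character $\psi$. The abelianization of $D$ has exponent $p$, so $\psi^p=1$. Evaluation of forms of degree $p$ at $x$ would then be an invariant functional, contradicting $\chi_0\ne1$. Hence $Z^D$ is empty.
\qed

\section{Assembling the pieces, and proof of the embedding theorem}\label{s:proof}

Let $Y'\to Y$ and $\Gamma$ be as in Theorem~\ref{t:embed}.

\bpoint{The Fano manifold $Z$}\label{s:Z}
For every prime $p$ and every test pair $(D,C)$ with $D\subset\Gamma$, Proposition~\ref{p:fano} gives a $D$-equivariant embedding $e:Y'\to Z_{D,C}$. We pass from $D$ to $\Gamma$ by the usual coinduction. Put
\[
\Map_D(\Gamma,Z_{D,C})=\{f:\Gamma\to Z_{D,C}\ :\ f(dg)=d\cdot f(g)\text{ for all }d\in D,\ g\in\Gamma\},
\]
with $\Gamma$ acting by $(h\cdot f)(g)=f(gh)$. This is a product of $[\Gamma:D]$ copies of $Z_{D,C}$. Evaluation at $1$ is a $D$-equivariant map from it to $Z_{D,C}$, and $y\mapsto(g\mapsto e(gy))$ is a $\Gamma$-equivariant map to it from $Y'$.

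Choose also a $\Gamma$-equivariant closed embedding $Y'\subset\PP^N$, and define
\[
Z=\PP^N\times\prod_{(D,C)}\Map_D(\Gamma,Z_{D,C}).
\]
This is a Fano manifold, and $Y'$ embeds in it equivariantly. Since $\Gamma$ acts freely on $Y'$, we have $Y'\subset Z^\circ$.

\tpoint{Claim}\label{cl:sylow}
{\em Every $p$-subgroup of $\Gamma$ has cyclically ramified action on $Z$.}

\begin{proof}
Let $(D,C)$ be a test pair in $\Gamma$, and let $F$ be a connected component of $Z^C$. The $D$-equivariant map $Z\to Z_{D,C}$ sends $F$ into the finite set $Z_{D,C}^C$, hence to a single point. If $D$ preserved $F$, it would fix that point, which is impossible. Now apply Lemma~\ref{l:test}.
\end{proof}

\bpoint{The variety $X$}
Let $X\to Z/\Gamma$ be a projective resolution which is an isomorphism over the smooth open set $X^\circ=Z^\circ/\Gamma$. Then $Y=Y'/\Gamma$ is a closed subvariety of $X$ contained in $X^\circ$, and the torsor $Z^\circ\to X^\circ$ restricts to $Y'\to Y$. Fano manifolds are rationally connected \cite{Ca,KMM}, and there is a dominant rational map from $Z$ to $X$. So $X$ is rationally connected.

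\epoint{Proof of Theorem~\ref{t:embed}}
If $\Gamma$ is a $p$-group, all three parts follow from Claim~\ref{cl:sylow} and Proposition~\ref{p:extend}. (In (c), the holomorphic isomorphism of torsors is algebraic over $Y$ by GAGA, because $Y$ is projective.)

It remains to prove (a) and (b) for an arbitrary nontrivial $\Gamma$. Let $u$ be a class as in (a) or (b), and let $u^\circ$ be its pullback to $X^\circ$. It suffices to extend $u^\circ$ to $X$.

Let $P$ be a Sylow subgroup of $\Gamma$. By Claim~\ref{cl:sylow} and Proposition~\ref{p:extend}, the pullback of $u|_P$ to $Z^\circ/P$ extends to a resolution $X'$ of $Z/P$. (Here $Z^\circ$ is still the free locus of $\Gamma$, which is contained in that of $P$.) Take the closure of $Z^\circ/P$ in $X'\times X$, and resolve it without changing $Z^\circ/P$. We obtain a smooth projective variety $X_P$ with a morphism $f:X_P\to X$, whose restriction over $X^\circ$ is the finite \'etale cover $Z^\circ/P\to X^\circ$. Pulling back from $X'$, we also obtain a class $u_P$ on $X_P$ extending $f^*u^\circ$. The Gysin map $f_*$ commutes with restriction to open sets, so
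\[
(f_*u_P)|_{X^\circ}=f_*f^*u^\circ=[\Gamma:P]\,u^\circ.
\]
As $P$ runs over the Sylow subgroups, the indices $[\Gamma:P]$ have greatest common divisor $1$. So an integral combination of the classes $f_*u_P$ extends $u^\circ$.
\qed

\section{Consequences for cycles, unramified cohomology, and torsors}\label{s:cons}

\point\label{s:GS}
We use the theorem of Godeaux and Serre in the following form (\cite{Se1}, \cite[Prop.~6.6]{AH}). \emph{For every finite group $\Gamma$ and every $n$, there is a smooth projective variety $Y$ with an \'etale $\Gamma$-cover such that $H^i(\Gamma,\F_p)\to H^i(Y,\F_p)$ is injective for $i\le n$.}

We also use the Milnor operations $Q_j$ on mod $p$ cohomology \cite{Mi}. The operation $Q_j$ is a graded derivation of degree $2p^j-1$, and $Q_0$ is the Bockstein. If $x$ has degree $1$ and $y=Q_0x$, then $Q_jx=y^{p^j}$ and $Q_jy=0$.

\tpoint{Proposition}\label{p:milnor}
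{\em For every prime $p$ and every $i\ge2$, there are a smooth projective rationally connected variety $X$ and a class $v\in H^i(X,\F_p)$ with $Q_{i-2}\cdots Q_0\,v\ne0$.}

\begin{proof}
Take $\Gamma=\Z/p^2\times(\Z/p)^{i-1}$. Let $x_1,\dots,x_i\in H^1(\Gamma,\F_p)$ be the standard generators, put $y_l=Q_0x_l$, and let $u=x_1x_2\cdots x_i$. Since $x_1$ lifts to $\Z/p^2$, we have $y_1=0$. We also have $x_1^2=0$: this is automatic for odd $p$, and $x_1^2=y_1$ for $p=2$.

On a cyclic subgroup, each $x_l$ restricts to a multiple $c_lx$ of one class $x$. From $x_1^2=0$ we see that $c_1=0$ or $x^2=0$. In either case $u$ restricts to zero. On the other hand, the derivation property gives
\[
Q_{i-2}\cdots Q_0\,u=\pm\,x_1\det\bigl(y_l^{p^j}\bigr)_{2\le l\le i,\ 0\le j\le i-2}.
\]
This is nonzero by the K\"unneth formula, since $y_2,\dots,y_i$ are algebraically independent.

Choose $Y$ as in \S\ref{s:GS}, with $n$ at least the degree of this class, and embed it in $X$ by Theorem~\ref{t:embed}. By part (b), the image of $u$ on $Y$ extends to a class $v$ on $X$. Then $Q_{i-2}\cdots Q_0\,v$ is nonzero, because its restriction to $Y$ is nonzero.
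\end{proof}

For $i=2$ this produces $p$-torsion in $H^3(X,\Z)$, the invariant of Artin and Mumford \cite{AM}. The case $i=3$ gives our first application.

\epoint{Proof of Theorem~\ref{t:AH}}
Take $i=3$, and let $\alpha\in H^4(X,\Z)$ be the integral Bockstein of $v$. Then $p\alpha=0$, the reduction of $\alpha$ is $Q_0v$, and $Q_1Q_0v\ne0$. By \cite{AH} (see also \cite{To}), $Q_1$ kills the reduction of every algebraic class on a smooth projective variety. (On the reduction of an integral class, $Q_1$ agrees up to sign with the operation used there, which is $Sq^3$ for $p=2$ and $\beta P^1$ for odd $p$.) The condition $Q_1Q_0v\neq 0$ depends only on the homotopy type.
\qed

\medskip
Unirational varieties with nonzero unramified cohomology in high degree were found by Peyre, Asok and Schreieder \cite{Pe,As,Sch}. The new feature of the next statement is that the nonvanishing is forced by the homotopy type, and so persists under all smooth projective deformations.

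\tpoint{Corollary}\label{c:nr}
{\em Let $X$ be as in Proposition~\ref{p:milnor}, and let $X'$ be any smooth projective variety homotopy equivalent to $X$. Then the map $H^i(X',\F_p)\to H^i(\C(X'),\F_p)$ is nonzero. In particular $H^i_{nr}(X',\F_p)\ne0$.}

\begin{proof}
We use a known argument with motivic operations; compare \cite{TY}. Regard $v$ as a class on $X'$, and suppose that it vanishes at the generic point. By the norm residue theorem \cite{Vo3} and \cite{BO}, the sequence
\[
H^{i,i-1}_{\mathrm{mot}}(X',\F_p)\longrightarrow H^i(X',\F_p)\longrightarrow H^i(\C(X'),\F_p)
\]
is exact. So $v$ lifts to a motivic class $\tilde v$ of bidegree $(i,i-1)$. The motivic operation $Q_j$ has bidegree $(2p^j-1,p^j-1)$, and its topological realization is $Q_j$ \cite{Vo1,Vo2}. Thus $Q_{i-2}\cdots Q_0\,\tilde v$ has a bidegree $(c,d)$ with $c-2d=(2-i)+(i-1)=1$. The motivic cohomology of a smooth variety vanishes for $c>2d$. Hence $Q_{i-2}\cdots Q_0\,v=0$, a contradiction.
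\end{proof}

\point
To treat connected groups we need the following standard fact (compare \cite{Fe}).

\tpoint{Lemma}\label{l:finite}
{\em Let $G$ be a connected linear algebraic group. For all $p$ and $n$, there is a finite $p$-subgroup $\Gamma\subset G$ such that $H^i(BG,\F_p)\to H^i(B\Gamma,\F_p)$ is injective for $i\le n$.}

\begin{proof}
Let $G_c$ be a maximal compact subgroup, so that $BG_c\simeq BG$. Let $T\subset G_c$ be a maximal torus, let $W_p$ be a Sylow $p$-subgroup of the Weyl group, and let $N$ be its preimage in the normalizer of $T$. The Euler characteristic of $G_c/N$ is the index of $W_p$ in the Weyl group, which is prime to $p$. So $H^*(BG_c,\F_p)\to H^*(BN,\F_p)$ is injective, by the transfer of \cite{BG}.

Write $|W_p|=p^e$. The extension class of $N$ in $H^2(W_p,T)$ is killed by $p^e$, so it comes from $H^2(W_p,T[p^e])$. Hence there is a finite subgroup $\Gamma_e\subset N$ that surjects onto $W_p$ and meets $T$ in $T[p^e]$. For $r\ge e$ put $\Gamma_r=T[p^r]\,\Gamma_e$. The union of these $p$-groups is an extension of $W_p$ by the discrete group $T[p^\infty]$. The map $BT[p^\infty]\to BT$ is an isomorphism on mod $p$ homology, so the Serre spectral sequence gives
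\[
H_*(BN,\F_p)=\varinjlim_r H_*(B\Gamma_r,\F_p).
\]
The left side is finite-dimensional in each degree. So for large $r$ the map $H_i(B\Gamma_r,\F_p)\to H_i(BN,\F_p)$ is surjective for all $i\le n$. Take $\Gamma=\Gamma_r$ and dualize.
\end{proof}

\epoint{Proof of Theorem~\ref{t:BG}}
Take $\Gamma\subset G$ as in Lemma~\ref{l:finite}, then $Y$ as in \S\ref{s:GS}, and then $X$ and the $G$-torsor as in Theorem~\ref{t:embed}(c). The composite $H^i(BG,\F_p)\to H^i(X,\F_p)\to H^i(Y,\F_p)$ equals the composite $H^i(BG,\F_p)\to H^i(B\Gamma,\F_p)\to H^i(Y,\F_p)$, which is injective for $i\le n$.
\qed

\epoint{Example}
For $(G,p)=(G_2,2)$, $(F_4,3)$ or $(E_8,5)$, the reduction of the generator of $H^4(BG,\Z)$ is not killed by $Q_1$ \cite{PY}. So there is a $G$-torsor on a smooth projective rationally connected variety whose characteristic class of degree $4$ is not algebraic.

\point
Theorem~\ref{t:embed} also applies to varieties that are not of Godeaux--Serre type. We end with one instance.

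\tpoint{Corollary}\label{c:abelian}
{\em Let $Y$ be an abelian variety and $m$ a positive integer. Then $Y$ embeds in a smooth projective rationally connected variety $X$ such that $H^i(X,\Z/m)\to H^i(Y,\Z/m)$ is surjective for all $i\ge2$.}

\begin{proof}
Apply Theorem~\ref{t:embed} to multiplication by $2m$, so that $\Gamma=Y[2m]$. The ring $H^*(Y,\Z/m)$ is generated by classes $x\in H^1(\Gamma,\Z/m)$, and each of these lifts to $\Z/2m$. We have $x^2=0$. Indeed, the square of the tautological class of $H^1(\Z/2m,\Z/2m)$ is killed by $2$ in $H^2(\Z/2m,\Z/2m)\cong\Z/2m$, so it is divisible by $m$.

On a cyclic subgroup, two such classes $x,x'$ restrict to integer multiples $cz,c'z$ of one class $z$, and $2z^2=0$. If $c$ is even, then $cc'z^2=0$. If $c$ is odd, then $z^2=(cz)^2=0$. So every product of two or more classes of degree $1$ vanishes on all cyclic subgroups, and part (b) of the theorem applies.
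\end{proof}

For $\dim Y\ge2$ the corresponding statement with rational coefficients is false, because $X$ has no nonzero holomorphic $2$-forms.

\end{document}
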